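# Non-algebraic symplectic Fano manifolds: dimension eight, and simply connected examples

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed symplectic manifold is *Fano* if its symplectic class equals its first Chern class. In dimension four all such manifolds are algebraic. The known non-algebraic examples have dimension at least twelve and infinite fundamental group. We construct non-algebraic examples in every even dimension at least eight, with fixed Betti numbers and unbounded degree. This leaves only dimension six open in a question of Fine, Krasnov and Panov. We also construct simply connected examples of infinitely many homotopy types in dimension 24. Thus Kollár–Miyaoka–Mori boundedness fails symplectically, even for simply connected manifolds.

## 1. Introduction

A closed connected symplectic manifold $(M^{2n},\Omega)$ is a *symplectic Fano manifold* if $[\Omega]=c_1(M,\Omega)$ in real cohomology. Its *degree* is $c_1^n[M]$. If $\Omega$ has a compatible complex structure, then $M$ is a Fano variety. Smooth Fano varieties are simply connected and form finitely many deformation families in each dimension [KMM].

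Fine and Panov [FP, §1.5] asked for the lowest dimension containing a non-algebraic symplectic Fano manifold, and for the lowest dimension in which the degree is unbounded. The first question reappears in Fine–Krasnov–Panov [FKP, §4.2], where it motivates their conjecture on positive definite connections. The best previous results known to me are the following.

* In dimension four, every symplectic Fano manifold is a del Pezzo surface. This rests on work of Gromov, McDuff and Taubes; see [Mc1, OO].
* In dimension six, one with a nontrivial Hamiltonian circle action is simply connected [LP].
* In every even dimension at least twelve, there are non-algebraic examples of unbounded degree [FP]. They come from Reznikov's twistor spaces of hyperbolic manifolds [Re] and have infinite fundamental group. See [KSZ, §1] for a 2026 account.

Let $\Sigma_g$ be a Riemann surface of genus $g$, and let $\mathcal O(1,k)$ be a line bundle of bidegree $(1,k)$ on $\mathbb{CP}^1\times\Sigma_g$. Consider the projective fourfold
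$$M_{g,k}=\mathbb P\big(\mathcal O\oplus\mathcal O(1,k)\big)\times\mathbb{CP}^1 .$$

**Theorem A.** *There are constants $g_0\ge2$ and $C>0$ such that, for all $g\ge g_0$ and $k\ge Cg$, the 8-manifold $M_{g,k}$ has a symplectic form $\Omega$ with*
$$[\Omega]=c_1(M_{g,k},\Omega),\qquad c_1^4=32\,\big(k-12(g-1)\big).$$

Since $\pi_1(M_{g,k})=\pi_1(\Sigma_g)$, these manifolds are not homotopy equivalent to Fano varieties. Taking products with $\mathbb{CP}^1$ gives the following.

**Corollary.** *In every even dimension at least eight there are non-algebraic symplectic Fano manifolds with fixed fundamental group, fixed Betti numbers and arbitrarily large degree.*

So the answer to each question of Fine and Panov is six or eight. The second result shows that the fundamental group is not the only difference between the symplectic and algebraic categories.

**Theorem B.** *There is a sequence of simply connected symplectic Fano manifolds of dimension $24$ whose degrees and Euler characteristics tend to infinity. In particular, all but finitely many are not homotopy equivalent to a smooth Fano variety.*

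Products give the same statement in all higher even dimensions. To my knowledge these are the first simply connected non-algebraic examples. I do not settle dimension six, nor the conjecture on positive definite connections in [FKP, §4.3].

**Method.** The manifold $M_{g,k}$ fibres over $\Sigma_g$ with fibre $N=\mathbb F_1\times\mathbb{CP}^1$, where $\mathbb F_1$ is the one-point blow-up of $\mathbb{CP}^2$. In §3 we reduce Theorem A to an inequality in the Hamiltonian group of $N$. If the inequality fails, the Hahn–Banach theorem produces a quasimorphism of defect at most $1$ with certain normalisations (§4). We show that such a quasimorphism is concentrated near the central toric fibre (§5). The lantern relation then forces its defect to be at least $12/11$ (§6). The argument does not give explicit values of $g_0$ and $C$.

Several ideas are borrowed. The link between Hamiltonian fibrations, Hofer geometry and commutators is due to Polterovich [Po] and Entov [En]. Section 4 is an ordered version of Bavard duality [Ba]. Section 5 uses the quasi-state viewpoint of Entov–Polterovich [EP] and the method of probes [Mc2, ABM, Br].

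Theorem B is proved independently in §7. It combines the Kummer-type construction of [FP, §4] with Margulis' normal subgroup theorem.

## 2. The fibre and its Hamiltonian group

We use the convention $\iota_{X_H}\omega=dH$, and circle actions have period one. Write $D(A)=\{w\in\mathbb C:\pi|w|^2<A\}$, and call $u=\pi|w|^2$ the *area coordinate*.

### 2.1. The fibre

Let $(N,\omega)$ be the toric manifold with moment map $\Phi=(x,h,z)$ and polytope
$$P=\{x\ge-1,\quad y\ge-1,\quad |h|\le1,\quad |z|\le1\},\qquad y:=h-x .$$
Then $N=\mathbb F_1\times S^2$ and $[\omega]=c_1(N)$. The function $h$ generates the rotation of the fibres of $\mathbb F_1=\mathbb P(\mathcal O\oplus\mathcal O(1))$. The vertices of $P$ are
$$(-1,-1,\pm1),\quad(0,-1,\pm1),\quad(-1,1,\pm1),\quad(2,1,\pm1).$$
Put $T_p=\Phi^{-1}(p)$.

Delzant's construction presents $\mathbb F_1$ as a reduction of $\mathbb C^4$, with $\pi|\xi_j|^2=1+x,\ 1+y,\ 1+h,\ 1-h$ for $j=1,2,3,4$. This gives three facts.

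**(N1)** A Hamiltonian diffeomorphism exchanges $x$ and $y$ and preserves $z$: use $SU(2)$ acting on $(\xi_1,\xi_2)$. Another preserves $x,y$ and reverses $z$.

**(N2)** The region $\{x<0\}$ is symplectomorphic to $D(1)\times S^2\times S^2$, with area coordinate $1+x$ and height functions $h,z$. To see this, fix the gauge $\xi_2>0$.

**(N3)** Put $u_1=1+x$, $u_2=1-h$, $u_3=1+z$. The region where all $u_i<3/2$ is $D(3/2)^3$, with area coordinates $u_i$. Here fix $\xi_2,\xi_3>0$.

### 2.2. The group

Let $G=\widetilde{\mathrm{Ham}}(N)\times\mathbb R$. A time-dependent Hamiltonian $H$, not necessarily normalised, defines an element $[H]\in G$. It consists of the class of the flow $\phi_H^t$ and the average of $H$ over $[0,1]\times N$. Every element arises this way, and
$$[H][K]=[H\#K],\qquad (H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1},\qquad [H]^{-1}=[-H_t\circ\phi_H^t].$$
The conjugates of $[H]$ are the elements $[H\circ\psi]$ with $\psi\in\mathrm{Ham}(N)$. If $F$ is autonomous and Poisson commutes with every $H_t$, then $[H][F]=[F][H]=[H+F]$. Constant Hamiltonians give central elements.

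Write $a\le b$ if $a^{-1}b=[K]$ for some $K\ge0$. This relation is transitive and invariant under left and right multiplication. Also, $H\le K$ implies $[H]\le[K]$.

For $\epsilon>0$, choose a smooth $\chi_\epsilon:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-2\epsilon]$ and to $0$ on $[-\epsilon,\infty)$.

**Lemma 2.1.**

(a) *Each of $h\chi_\epsilon(x)$ and $h\chi_\epsilon(y)$ is carried to its negative by a Hamiltonian diffeomorphism.*

(b) *For each integer $j\ge0$ there is a product $\gamma_j$ of two commutators with $\gamma_j[-1]\le[jh]$.*

*Proof.* (a) In the model (N2), turn the first sphere upside down. Cut off the generating Hamiltonian by a function of $x$ that is supported in $\{x<0\}$ and equals $1$ on $\{x\le-\epsilon\}$. For $y$, use (N1).

(b) If $F\circ\psi=-F$, then $[F/2]$ is conjugate to its inverse, so $[F]=[F/2]^2$ is a commutator. Hence $[jh]=\gamma_j[jr]$, where $\gamma_j$ is a product of two commutators and
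$$r=h\,\big(1-\chi_\epsilon(x)-\chi_\epsilon(y)\big).$$
If $h=x+y\ge0$, at most one cut-off is nonzero, so $r\ge0$. If $h\le-4\epsilon$, at least one cut-off equals $1$, so again $r\ge0$. Thus $r\ge-4\epsilon$ everywhere. Take $4j\epsilon\le1$. ∎

## 3. From an inequality to a symplectic form

**Proposition 3.1.** *Let $g,k\ge1$. Suppose that a product $\gamma$ of $g$ commutators satisfies $\gamma[2g]\le[kh]$. Then $M_{g,k}$ has a symplectic form as in Theorem A.*

*Proof.* Write $\gamma=[kh-2g][K]^{-1}$ with $K\ge0$. Reparametrise time so that $K$ vanishes near $t=0,1$. Then $\gamma=[H]$ for a smooth 1-periodic Hamiltonian $H\le kh-2g$.

Decompose $\Sigma_g$ into a genus $g$ surface $\Sigma'$ with one boundary component, a collar $[0,1]_r\times S^1_t$, and a disc attached at $r=1$. Orient it by $dr\wedge dt$. Over $\Sigma'$ and the collar take the trivial $N$-bundle. On it we use the closed form $\Omega_0=\omega+d\alpha$, where $\alpha$ is a 1-form on the base with values in $C^\infty(N)$, defined as follows.

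*Over $\Sigma'$.* Both $\gamma$ and $\gamma^{-1}$ are products of $g$ commutators. So there is a flat principal $G$-bundle over $\Sigma'$ with boundary holonomy $\gamma$. Near the boundary, the path in $G$ generated by $H$ defines a section. It extends over $\Sigma'$ because $G$ is connected and simply connected.

Regard this section as a right-equivariant map $f:\widetilde{\Sigma'}\to G$, and put $\alpha=df\,f^{-1}$. Then $\alpha=H_t\,dt$ near the boundary. Locally $\omega+d\alpha$ is the pullback of $\omega$ by $(b,p)\mapsto f(b)^{-1}p$.

*Over the collar.* Let $\rho(r)$ increase from $0$ to $1$ and be constant near the ends. Put
$$\alpha=\big(H_t+\rho(r)(kh-2g+1-H_t)\big)\,dt .$$

Near $r=1$ we have $\Omega_0=\omega+k\,dh\wedge dt$. Glue in the product of the disc with $N$, using the loop $\phi^t_{kh}$. Then $\Omega_0$ extends over the disc as the pullback of $\omega$. Call the resulting bundle $\pi:M\to\Sigma_g$, and its vertical tangent bundle $V$.

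The form $\Omega_0$ restricts to $\omega$ on each fibre. On the $\Omega_0$-orthogonal complement of $V$ it vanishes, except over the collar. There it equals
$$\rho'(r)\,(kh-2g+1-H_t)\,dr\wedge dt\ \ge0 .$$
Let $\sigma$ be an area form on $\Sigma_g$ of total area one. Then $\Omega=\Omega_0+\pi^*\sigma$ is symplectic, and
$$c_1(M,\Omega)=c_1(V)+(2-2g)\pi^*[\sigma].$$

*The class of $\Omega$.* Define $\Omega_1$ in the same way as $\Omega_0$, using $\alpha_1=0$ over $\Sigma'$ and $\alpha_1=\rho\,kh\,dt$ over the collar. The form $\alpha-\alpha_1-(1-2g)\rho\,dt$ vanishes near $r=1$, so it extends by zero to $M$. Therefore
$$[\Omega]=[\Omega_1]+(2-2g)\pi^*[\sigma].$$

The class $[\Omega_1]-c_1(V)$ vanishes on the simply connected fibre, so it is a multiple of $\pi^*[\sigma]$. A maximum and a minimum of $h$ define two sections of $M$. The integrals of $\Omega_1$ over them are $k$ and $-k$. The integrals of $c_1(V)$ over them also sum to zero, because the isotropy weights at the two points are $(0,0,\pm1)$ with opposite signs. So the multiple is zero, and $[\Omega]=c_1(M,\Omega)$.

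*The manifold.* By construction $M$ is associated, through the circle action of $h$, to a circle bundle of degree $\pm k$. Thus $M=M_{g,\pm k}$, with the complex orientation and first Chern class. For a line bundle $L$ on a complex surface $S$,
$$c_1^3\big(\mathbb P(\mathcal O\oplus L)\big)=2L^2+6c_1(S)^2 .$$
Hence $c_1^4[M]=8\big(\pm4k+48(1-g)\big)$. This number is positive, so the sign is $+$. ∎

## 4. Duality

Call a function $\mu:G\to\mathbb R$ *admissible* if it has the following properties.

* **(Q1)** It is conjugation invariant, and additive on commuting pairs.
* **(Q2)** $|\mu(ab)-\mu(a)-\mu(b)|\le1$ for all $a,b$.
* **(Q3)** $\mu[K]\ge\min K$ for every Hamiltonian $K$.
* **(Q4)** $\mu[h]=0$.

**Proposition 4.1.** *Suppose there is no admissible function. Then there are integers $g_1\ge1$ and $k_1$, a number $\kappa>2g_1$, and a product $\gamma$ of $g_1$ commutators, such that $\gamma[\kappa]\le[k_1h]$.*

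*Proof.* Consider the rational vector space with basis $\{\langle a\rangle:a\in G\}\cup\{e\}$. Call
$$\langle bab^{-1}\rangle-\langle a\rangle\qquad\text{and, when }ab=ba,\qquad\langle ab\rangle-\langle a\rangle-\langle b\rangle$$
the *elementary relations*. Let $\mathcal C$ be the rational convex cone generated by:

* plus and minus the elementary relations, and $\pm\langle[h]\rangle$;
* the vectors $e+\langle a\rangle+\langle b\rangle-\langle ab\rangle$;
* the vectors $\langle[K]\rangle-ce$, where $c\in\mathbb Q$ and $K\ge c$.

We have $e\in\mathcal C$ and $\pm(\langle a\rangle+\langle a^{-1}\rangle)\in\mathcal C$. Since every Hamiltonian is bounded, each vector $v$ satisfies $te\pm v\in\mathcal C$ for large rational $t$.

Suppose $-e\notin\mathcal C$. Then $v\mapsto\inf\{t:te-v\in\mathcal C\}$ is finite and sublinear. By Hahn–Banach it dominates a real-valued $\mathbb Q$-linear functional $\mu$. This functional is nonnegative on $\mathcal C$ and has $\mu(e)=1$. Then $a\mapsto\mu\langle a\rangle$ is admissible; the lower bound in (Q2) follows from the upper bound by taking inverses. This contradicts the hypothesis.

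So $-e\in\mathcal C$. Clear denominators. Modulo integer combinations of elementary relations, we get
$$k\langle[h]\rangle-\sum_j\langle[K_j]\rangle\equiv\sum_{i=1}^p\big(\langle a_i\rangle+\langle b_i\rangle-\langle a_ib_i\rangle\big),\tag{1}$$
where $k\in\mathbb Z$, $K_j\ge c_j$ and $c:=\sum c_j>p$.

Let $\mathrm{cl}$ denote commutator length, taken to be infinite outside $[G,G]$. For $w=\sum n_i\langle d_i\rangle\in\mathbb Z[G]$, put
$$\|w\|=\limsup_{n\to\infty,\ n\text{ even}}\ \frac1n\,\mathrm{cl}\Big(\prod_i d_i^{\,nn_i}\Big).$$
Exchanging adjacent factors costs one commutator, independently of $n$. Hence $\|\cdot\|$ is well defined, symmetric and subadditive, and it vanishes on elementary relations.

We use Bavard's identity: in any group, $a^{2l}b^{2l}(ab)^{-2l}$ is a product of $l$ commutators ([Ba]; see the proof of [Ca, Lemma 2.24]). It gives $\|\langle a\rangle+\langle b\rangle-\langle ab\rangle\|\le\frac12$. So the left side of (1) has norm at most $p/2$.

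Consequently, for large even $n$, the element
$$\gamma=[nkh]\Big(\prod_j[K_j]^n\Big)^{-1}$$
is a product of $g_1$ commutators with $1\le g_1<nc/2$. Since $\prod_j[K_j]^n\ge[nc]$, we can take $\kappa=nc$ and $k_1=nk$. ∎

The next theorem is proved in §§5–6.

**Theorem 4.2.** *There is no admissible function on $G$.*

*Proof of Theorem A, assuming Theorem 4.2.* Take $\gamma,g_1,k_1,\kappa$ from Proposition 4.1, and put $q=\lfloor(g-2)/g_1\rfloor$. Since $\kappa>2g_1$, we have $q\kappa-1\ge2g$ for all large $g$.

Let $k\ge(|k_1|+1)g$ and $j=k-qk_1\ge0$. With $\gamma_j$ as in Lemma 2.1,
$$\gamma^q\gamma_j[2g]\ \le\ (\gamma[\kappa])^q\,\gamma_j[-1]\ \le\ [kh].$$
The element $\gamma^q\gamma_j$ is a product of at most $g$ commutators. Apply Proposition 3.1. ∎

## 5. Concentration near the central fibre

Throughout §§5–6, suppose that $\mu$ is admissible.

### 5.1. The measure and its null sets

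By (Q1), $\mu(a^n)=n\mu(a)$ for $n\in\mathbb Z$. By (Q3), it follows that $\mu[c]=c$ for constants $c$.

The function $\mu$ is monotone. Indeed, $a\le b$ implies $a^n\le b^n$, so $n\mu(b)\ge n\mu(a)-1$ for all $n\ge1$. In particular,
$$|\mu[H]-\mu[K]|\le\max|H-K|.\tag{2}$$

For autonomous $F$ put $\zeta(F)=\mu[F]$. This functional is monotone, invariant under $\mathrm{Ham}(N)$, and additive on Poisson commuting functions. By the Riesz theorem there is a probability measure $m$ on $P$ such that
$$\zeta(f\circ\Phi)=\int_Pf\,dm\qquad\text{for all smooth }f.$$
By (N1), $m$ is invariant under $x\leftrightarrow y$ and under $z\mapsto-z$. Together with (Q4), this shows that **the barycentre of $m$ is the origin**.

Call a compact set $Q\subset N$ *null* if some smooth $F\ge0$ is positive on $Q$ and has $\zeta(F)=0$. This property passes to compact subsets and is invariant under $\mathrm{Ham}(N)$. By monotonicity, $\zeta$ vanishes on all nonnegative functions supported close enough to a null set. Hence
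$$T_p\text{ is null}\iff p\notin\operatorname{supp}m .$$
In this case we also call the point $p$ null.

### 5.2. Probes

Let $I$ be a chord through the interior of $P$, with primitive integer direction $v$. Call an endpoint *regular* if it lies in the interior of a facet whose primitive normal pairs to $\pm1$ with $v$.

The 2-torus annihilating $v$ acts freely on $\Phi^{-1}(I)$, once the fibres over irregular endpoints are removed. The quotient is a symplectic surface, on which area is measured by lattice length along $I$. It is a sphere if both ends are regular, and an open disc if exactly one is.

Compactly supported Hamiltonian isotopies of this surface lift to $N$: pull back the Hamiltonian and extend it invariantly. Embedded closed discs of equal area in a disc or a sphere are Hamiltonian isotopic. We obtain the following standard facts [Mc2, ABM, Br].

**(P1)** If both ends of $I$ are regular, fibres over interior points symmetric about its midpoint are Hamiltonian isotopic.

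**(P2)** Suppose $I$ has a regular end, and take any embedded closed disc of area $a$ in the reduced surface. The preimage of its boundary is Hamiltonian isotopic to the fibre at lattice distance $a$ from that end.

Apply (P1) in the three coordinate directions of $(x,h,z)$. Written in terms of $x,y,z$, the following moves preserve nullity of interior points:

1. $z\mapsto-z$;
2. $(x,y)\mapsto(y,x)$;
3. $y\mapsto-2x-y$ if $x<0$, and $y\mapsto-x-y$ if $x>0$, keeping $x$ fixed.

### 5.3. The support lies on eight segments

Let $R$ be the union of the segments joining the origin to the vertices of $P$.

**Lemma 5.1.** $\operatorname{supp}m\subset R$.

*Proof.* By Lemma 2.1(a), the functions $h\chi_\epsilon(x)$ and $h\chi_\epsilon(y)$ have integral zero. Let $\epsilon\to0$ and use $\int h\,dm=0$. This gives
$$\int h\,\big(1-\mathbf 1_{x<0}-\mathbf 1_{y<0}\big)\,dm=0 .$$
The integrand equals $|h|$ on $\{x,y<0\}\cup\{x,y\ge0\}$ and vanishes elsewhere. Therefore
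$$m\{x,y<0\}=m\{x,y\ge0,\ h>0\}=0.\tag{3}$$

*Interior points: the coordinates $x,y$.* By (3), points with $xy>0$ are null. On $\{x<0\}$ put $r=y/|x|$. Move 3 acts there by $r\mapsto2-r$.

* Points with $r<0$ are null, and hence so are points with $r>2$.
* A point with $x=0<y$ has a neighbourhood contained in $\{r>2\}\cup\{x,y\ge0,\ h>0\}$. This neighbourhood has measure zero, so the point is null. By move 2, points with $y=0<x$ are null too.
* If $0<r\le1$, moves 2 and 3 send $(x,y)$ to $(y,-x-y)$, which has just been shown to be null. Points with $1\le r<2$ are then null by move 3.

Thus a non-null interior point has $(x,y)$ on one of the four closed rays through $(-1,0)$, $(0,-1)$, $(-1,2)$, $(2,-1)$.

*Interior points: the coordinate $z$.* Moves 1–3 take such a point to $(x,h,z)=(-s,-s,-t)$, where $s=|h|$ and $t=|z|$. We must show that $s=t$.

Suppose $s>0$ and $t\ne s$. The chord in direction $(0,1,-1)$ has regular ends on the facets $h=-1$ and $z=-1$. By (P1) the point moves to $(-s,-t,-s)$. There $r=(s-t)/s\notin\{0,2\}$, so it is null.

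Suppose $s=0<t$. The chord in direction $(0,1,1)$ has regular ends $(0,t-1,-1)$ and $(0,1,1-t)$. By (P1) the point moves to $(0,t,0)$, which is null.

*Boundary points.* Let $p$ lie in an open face of codimension $l\ge1$. A neighbourhood of $T_p$ is modelled on $\mathbb C^l\times T^*T^{3-l}$, with $T_p=\{0\}\times T^{3-l}$. A small generic translation of $\mathbb C^l$ moves $T_p$ into a fibre over an interior point outside $R$. So $p$ is null. ∎

### 5.4. The support is small

**Lemma 5.2.** $\operatorname{supp}m\subset\frac1{11}R$.

*Proof.* Fix $\frac1{11}<s<1$ and put $a=1-s$, so that $10s>a$. Moves 1–3 connect the eight points $sv$, where $v$ is a vertex of $P$. So it suffices to prove that $p_0=(-s,s,-s)$ is null. We will displace $T_{p_0}$ inside a coisotropic submanifold whose relevant tori are all null.

**Step 1: a long path.** The circle action of $h$ is free on $\{h=s\}$. The quotient $W$ is a product of two spheres, with moment rectangle
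$$(x,z)\in[-1,1+s]\times[-1,1].$$
This rectangle meets $R$ exactly at the four corners of the inner rectangle $[-s,2s]\times[-s,s]$. Each side of the inner rectangle is at distance $a$ from the corresponding outer side.

For small $\eta>0$, consider the embedded polygonal path
$$(-1,-s)\to(2s,-s)\to(2s,s)\to(-s,s)\to(-s,-s+\eta).$$
Parametrise it by arc length $u\in[0,A)$, where $A=a+10s-\eta>2a$. It passes through $p_0$ at $u=a$. Its only other points in $R$ are its three corners.

Over each straight piece, the preimage in $W$ is the product of a disc or an annulus with a characteristic circle. We now modify the preimage near the corners. The modification is a form of the nodal trade [Sy], and it inserts a Chekanov torus [Ch].

**Step 2: turning a corner.** Let $v_1,v_2$ be the distances to the nearby vertical and horizontal sides of the outer rectangle. Use toric coordinates with $v_i=\pi|w_i|^2$, and put $\delta=v_1-v_2$. Near the corner the path is $\{\min(v_1,v_2)=a\}$, and $\delta$ is an arc-length parameter on it.

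Reduce by the circle action generated by $\delta$. The Hopf map $(\delta,w_1w_2)$ identifies $(\mathbb C^2\setminus0)/S^1$ with $\mathbb R^3\setminus0$. For $|\delta|<\eta$, let $S_\delta$ be the part of the reduced surface at level $\delta$ where $\min(v_1,v_2)<a+\eta$. It is a disc of area $a+\eta$, punctured at its centre when $\delta=0$.

Choose a smooth family of embedded closed discs $C_\delta\subset S_\delta$ of area $a$, with
$$C_\delta=\{\min(v_1,v_2)\le a\}\qquad\text{for }|\delta|\ge\eta/2 .$$
To do so, first choose $C_0$ avoiding the puncture, and extend the family to small $|\delta|$. For $\delta\neq0$ there is no puncture, and the space of embedded discs of area $a$ is connected. So on each side of zero the family can be continued to the round discs.

Let $L_\delta\subset W$ be the Lagrangian torus over $\partial C_\delta$. Near each corner, replace the toric fibres over the path by these tori. For small $\eta$ the three modifications are disjoint from each other and from the rest of the path. We obtain a smooth embedded hypersurface $Y\subset W$. The parameter $u$ is a function on $Y$, and its positive level sets are Lagrangian tori.

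**Step 3: the characteristics of $Y$.** On a corner piece the symplectic form restricts to $d\delta\wedge\theta_\delta$, where $\theta_\delta$ is a closed 1-form on $L_\delta$. The periods of $\theta_\delta$ are the $\delta$-derivatives of the periods of the Liouville form of $\mathbb C^2$.

The Hopf bundle is trivial over $\bigcup C_\delta$. So $H_1(L_\delta)$ has a basis consisting of an orbit and the boundary of a lift of $C_\delta$. Up to sign, their Liouville periods are $\delta$ and $a$. Hence $\theta_\delta$ has periods $\pm1$ and $0$. It also takes the constant value $\pm1$ on the generator of the circle action.

It follows that $\theta_\delta=d\vartheta$, where $\vartheta$ is a smooth $\mathbb R/\mathbb Z$-valued function that is a diffeomorphism on each orbit. The map $(\delta,\vartheta)$ is therefore a circle fibration whose fibres are the characteristics. The reduced area form is $d\delta\wedge d\vartheta$.

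Thus the characteristics fibre all of $Y$ over a disc of area $A$, with area coordinate $u$. The preimage $\widehat Y\subset N$ of $Y$ is then coisotropic, and its characteristics form a $T^2$-bundle over $D(A)$. This bundle is trivial. Decrease $A$ slightly, keeping $A>2a$. By the coisotropic neighbourhood theorem [Go], a neighbourhood of $\widehat Y$ is
$$D(A)\times\{(q,\xi)\in T^*T^2:|\xi|<\epsilon\},\qquad \widehat Y=\{\xi=0\}.$$

**Step 4: each torus $\{u=t,\ \xi=0\}$ with $a<t<A$ is null.** Away from the corners this follows from Lemma 5.1. Near a corner, apply (P2) to the chord $\{h=s,\ v_1-v_2=\delta\}$.

If $\delta\ne0$, the end of this chord near the outer corner is regular. So our torus is Hamiltonian isotopic to a fibre over a non-corner point of the inner rectangle. That fibre is null.

If $\delta=0$, the *opposite* end is regular, because the outer rectangle has unequal sides $2+s$ and $2$. The point at distance $a$ from that end has $v_1=v_2=1+s$. The four inner corners have $v_1\in\{1-s,\,1+2s\}$. So this point is null too.

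**Step 5: displacement.** By Step 4, $\zeta$ vanishes on sufficiently narrow nonnegative bump functions of $(u,\xi)$ centred at $(t,0)$, for each $t\in(a,A)$. These functions Poisson commute, so $\zeta$ vanishes on their finite sums. Hence every compact subset of $\{a<u<A,\ \xi=0\}$ is null.

Since $A>2a$, a compactly supported Hamiltonian isotopy of $D(A)$ moves the disc $\{u\le a\}$ into $\{a<u<A\}$. Cut it off in $\xi$ to get a Hamiltonian isotopy of $N$. It moves $T_{p_0}=\{u=a,\ \xi=0\}$ into a null set. ∎

## 6. The lantern relation

With $u_1,u_2,u_3$ as in (N3), define
$$\lambda(a)=\sum_{i=1}^3\int_P(a-u_i)_+\,dm .$$
By Lemma 5.2, each $u_i$ takes values in $[\frac{10}{11},\frac{13}{11}]$ on the support of $m$. Each has mean $1$. Therefore
$$\lambda(\tfrac12)=0,\qquad\lambda(\tfrac32)=\tfrac32.\tag{4}$$

At a point $sv$, with $v$ a vertex, we have $x_-+y_-=|h|=|z|=s$. Here $t_\pm=\max(\pm t,0)$. Using the symmetry $x\leftrightarrow y$ and the vanishing barycentre, we get
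$$\lambda(1)=\int(x_-+h_++z_-)\,dm=\frac12\int\big(x_-+y_-+|h|+|z|\big)\,dm\le\frac3{22}.\tag{5}$$

We will contradict (4) and (5) by letting one group act simultaneously on the three discs of (N3). Fix $\frac25<b<\frac12$ and $3b<A<A'<\frac32$. Note that $A>\frac{13}{11}$.

**Lemma 6.1.** *There is a function $\nu:\mathrm{Ham}_c(D(A))\to\mathbb R$ with the following properties.*

(a) *It is homogeneous, and $|\nu(\phi\psi)-\nu(\phi)-\nu(\psi)|\le1$.*

(b) *$|\nu(\psi\,\phi^1_E)-\nu(\psi)|\le3\max|E|$ for every compactly supported Hamiltonian $E$.*

(c) *For a compactly supported radial Hamiltonian $F(u)$, we have $\nu(\phi_F^1)=\sum_i\int F(u_i)\,dm$.*

*Proof.* Choose smooth cut-offs $\chi_0,\chi_1$ with values in $[0,1]$. Let $\chi_0$ equal $1$ on $[0,A]$ and be positive exactly on $[0,A')$. Let $\chi_1$ equal $1$ on $[0,A']$ and have support in $[0,\frac32)$.

Write $w_1,w_2,w_3$ for the disc coordinates in (N3). For a compactly supported Hamiltonian $f_t$ on $D(A)$, define functions on $N$ by
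$$\hat f_t=\prod_i\chi_1(u_i)\cdot\sum_if_t(w_i),\qquad\beta=1-\prod_i\chi_0(u_i).$$
Every $\hat f_t$ Poisson commutes with $\beta$, because $\chi_0$ is constant near the support of $f_t$. On the invariant set $U=\{\beta<1\}=D(A')^3$, the flow of $\hat f$ is the product of three copies of the flow of $f$. Also $\zeta(\beta)=0$, by Lemma 5.2.

We use the following observation.

$(*)$ *If $H$ and $H'$ Poisson commute with $\beta$ at all times and agree on $U$, then $\mu[H]=\mu[H']$.*

Indeed, $H\le H'+n\beta$ for some integer $n$. So $\mu[H]\le\mu[H']+n\zeta(\beta)=\mu[H']$, and the reverse inequality follows by symmetry.

Set $\nu(\phi_f^1)=\mu[\hat f]$. We check that this is well defined. The group $\mathrm{Ham}_c(D(A))$ is simply connected, by Smale's theorem [Sm] and Moser's argument. So two Hamiltonians with the same time-one map are joined by a smooth family $f^\tau$ with constant time-one map.

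By the usual variation formula, the path $\tau\mapsto[\hat f^\tau][\hat f^0]^{-1}$ is generated by
$$B_\tau=\Big(\int_0^1\partial_\tau\hat f^\tau_t\circ\phi^t_{\hat f^\tau}\,dt\Big)\circ(\phi^1_{\hat f^\tau})^{-1}.$$
The same expression for $f^\tau$ on the disc is compactly supported and generates a constant path, so it is zero. Thus $B_\tau$ vanishes on $U$. It also Poisson commutes with $\beta$. By $(*)$,
$$\mu[\hat f^1]=\mu[B\#\hat f^0]=\mu[\hat f^0].$$

Next, $(*)$ gives $\mu[\widehat{f\#f'}]=\mu([\hat f][\hat f'])$, and likewise for powers and inverses. This proves (a). Part (b) follows from (2). Part (c) follows from the definition of $m$. ∎

Like every homogeneous quasimorphism, $\nu$ is conjugation invariant and additive on commuting elements [Ca, §2.2].

**Lemma 6.2.** $\lambda(3b)-3\lambda(2b)+3\lambda(b)\le1$.

*Proof.* Fix a disc with three holes, $S$, carrying an area form $\sigma$ of total area one. Let $c_0$ be a curve parallel to the outer boundary, and let $c_1,c_2,c_3$ be parallel to the inner boundaries.

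We use the lantern relation of Dehn and Johnson [FM, §5.1]. It provides curves $d_1,d_2,d_3$, each enclosing two holes, such that
$$\tau_{d_1}\tau_{d_2}\tau_{d_3}\simeq\tau_{c_0}\tau_{c_1}\tau_{c_2}\tau_{c_3}$$
relative to the boundary. Here the $\tau$'s are Dehn twists of the same handedness. Either handedness is allowed, after reordering the $d_i$.

Represent each twist by a standard area-preserving twist in an annulus. In symplectic coordinates $(u,\vartheta)$ on that annulus, it is generated by $F(u)$, where $F'$ increases from $-1$ near the inner boundary to $0$ near the outer boundary. Choose the annuli for $c_0,\dots,c_3,d_3$ to be pairwise disjoint. Then
$$\tau_{d_1}\tau_{d_2}=\tau_{c_0}\tau_{c_1}\tau_{c_2}\tau_{c_3}\tau_{d_3}^{-1}\,\psi.\tag{6}$$
By Moser's argument, $\psi$ is the endpoint of a symplectic isotopy supported in the interior of $S$. Since $S$ is planar, a closed 1-form vanishing near $\partial S$ is exact. So the isotopy has a Hamiltonian $E_t$ that is locally constant near $\partial S$ and zero near the outer boundary.

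Now rescale. For small $\epsilon$, embed $(S,\epsilon\sigma)$ symplectically in $D(A)$ so that each hole is a disc of area $b$. Extend all the maps in (6) by the identity. The map $\psi$ is generated by $\epsilon E_t$, extended by constants. By Lemma 6.1(b), it changes $\nu$ by $O(\epsilon)$.

Suppose the annulus of a twist surrounds a disc of area $a$. The twist is then conjugate in $\mathrm{Ham}_c(D(A))$ to the time-one map of a radial Hamiltonian $F(u)$ with
$$F'=-1\text{ on }[0,a],\qquad -1\le F'\le0,\qquad F=0\text{ on }[a+\epsilon,A).$$
On the inner disc this flow makes exactly one full turn, so its time-one map is the identity there. We have $|F-(a-u)_+|\le\epsilon$. By Lemma 6.1(c), for $i=1,2,3$,
$$\nu(\tau_{c_0})=\lambda(3b)+O(\epsilon),\qquad\nu(\tau_{c_i})=\lambda(b)+O(\epsilon),\qquad\nu(\tau_{d_i})=\lambda(2b)+O(\epsilon).$$

The five twists on the right of (6) commute. Hence
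$$1\ \ge\ \nu(\tau_{d_1}\tau_{d_2})-\nu(\tau_{d_1})-\nu(\tau_{d_2})=\lambda(3b)+3\lambda(b)-3\lambda(2b)+O(\epsilon).$$
Let $\epsilon\to0$. ∎

*Proof of Theorem 4.2.* Let $b\to\frac12$ in Lemma 6.2, and use (4) and (5):
$$1\ \ge\ \frac32-\frac9{22}=\frac{12}{11}.$$
This contradiction proves Theorem 4.2, and with it Theorem A. ∎

## 7. Simply connected examples

We resolve the singularities of a symplectic Fano orbifold. To preserve the Fano condition, the resolution must have a prescribed size, so the singular loci must be far apart. For simple connectivity, their stabilisers must generate the orbifold fundamental group. Lattices of higher rank let us meet both requirements.

### 7.1. The local model

Let $Z=SO_0(6,1)/U(3)$ be the bundle of positively oriented orthogonal complex structures over hyperbolic space $\mathbb H^6$. Its fibre is $\mathbb{CP}^3$. Let $\mathcal H$ be the horizontal bundle, with its tautological complex structure.

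We use the following facts from [Re] and [FP, §5]. The Chern form $\omega_Z$ of the invariant connection on $\det\mathcal H^*$ is symplectic. There is an invariant compatible almost complex structure, with an $\omega_Z$-orthogonal splitting
$$TZ=\Lambda^2\mathcal H^*\oplus\mathcal H$$
into vertical and horizontal parts. In particular $\det TZ\cong\det\mathcal H^*$ equivariantly. So $\omega_Z$ represents $c_1$ on every manifold quotient.

On horizontal vectors at $(p,J)$ we have
$$\omega_Z(v,v')=\tfrac1{2\pi}\langle Jv,v'\rangle .$$
Invariance determines this formula up to a constant. To find the constant, take a totally geodesic plane $\Pi$ and a parallel $J$ along it that preserves $T\Pi$. There $\mathcal H$ is the sum of $T\Pi$ and a flat bundle. So $\omega_Z$ restricts to $1/2\pi$ times the hyperbolic area form.

**Lemma 7.1.** *Let $r$ be the distance from $o\in\mathbb H^6$. The function $\cosh r-1$ generates a circle action on $Z$. The action fixes the fibre over $o$ and is free elsewhere. Its time-$\frac12$ map is induced by the point reflection in $o$.*

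*Proof.* At $(p,J)$ with $p\ne o$, the Hamiltonian vector field is the horizontal lift of $-2\pi\sinh r\,J\partial_r$. Let $\Pi$ be the totally geodesic plane tangent to $\partial_r$ and $J\partial_r$. It contains $o$.

The normal bundle of $\Pi$ is flat, so $J$ extends to a parallel section along $\Pi$. The flow preserves this section and rotates it about $o$ with period one. The point reflection also preserves the section, since it preserves its value at $o$. It acts on the section as the rotation by $\pi$. ∎

Put $\mathcal Z=Z\times Z$, which has dimension $24$. For $o=(o_1,o_2)\in\mathbb H^6\times\mathbb H^6$, set
$$H_o=\cosh r_1+\cosh r_2-2 .$$
This proper function generates a circle action. The action is free away from its fixed set $F_o=\mathbb{CP}^3\times\mathbb{CP}^3$, which has complex codimension six. Its time-$\frac12$ map is the reflection in $o$.

For small $t>0$, the reduced space at level $t$ is a $\mathbb{CP}^5$-bundle over $F_o$, in which a line in a fibre has area $t$. There are no positive critical values. So by the Duistermaat–Heckman theorem, every reduced space at a level $t>0$ is a symplectic deformation of this bundle, and the class $\ell$ of such a line has area $t$.

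### 7.2. The lattices

Let $\alpha$ be a root of $t^3-3t+1$. Two of its real conjugates are positive and one is negative. So the quadratic form
$$Q=x_1^2+\dots+x_6^2-\alpha x_7^2$$
has signatures $(6,1)$, $(6,1)$, $(7,0)$ at the three places of $\mathbb Q(\alpha)$.

Let $\Gamma$ consist of the elements of $SO(Q)$, over the ring of integers, that lie in the identity component at the first two places. By restriction of scalars and the compactness criterion, $\Gamma$ is an irreducible cocompact lattice in $SO_0(6,1)^2$ [WM, Ch. 5]. It contains $\iota=\mathrm{diag}(-1,\dots,-1,1)$.

For a large prime $p$, let $\Gamma(p)$ be the principal congruence subgroup, and put $\Gamma_p=\Gamma(p)\cup\iota\,\Gamma(p)$.

**Lemma 7.2.** *For large $p$, every nontrivial torsion element of $\Gamma_p$ is a point reflection of $\mathbb H^6\times\mathbb H^6$. The minimal distance between distinct centres of these reflections tends to infinity with $p$. The reflections generate a subgroup $\Delta_p$ of finite index in $\Gamma_p$.*

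*Proof.* By cocompactness, only finitely many conjugacy classes in $\Gamma$ move some point by at most a given distance. The subgroups $\Gamma(p)$ are normal, and each nontrivial element lies in only finitely many of them. So the minimal displacement $L_p$ of a nontrivial element of $\Gamma(p)$ tends to infinity. In particular $\Gamma(p)$ is torsion-free for large $p$.

A nontrivial torsion element $\tau\in\Gamma_p$ therefore satisfies $\tau^2=1$ and $\tau\equiv\iota\pmod p$. Its trace is an integer in $[-7,7]$ congruent to $-5$, so it equals $-5$. Thus the fixed space of $\tau$ is a line. At both noncompact places this line is timelike, because $\tau$ preserves time orientation. Hence $\tau$ is a point reflection.

If $\tau\ne\tau'$ have centres $o,o'$, then $\tau\tau'$ is a nontrivial element of $\Gamma(p)$. It moves $o'$ by $2d(o,o')$, so $d(o,o')\ge L_p/2$.

Finally, we apply Margulis' normal subgroup theorem [Ma, Ch. IV]. It concerns an irreducible lattice in a connected centre-free semisimple group of real rank at least two, without compact factors. Every nontrivial normal subgroup of such a lattice has finite index. This applies to $\Delta_p\triangleleft\Gamma_p$. ∎

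### 7.3. Proof of Theorem B

Let $o$ range over the centres in Lemma 7.2. The tubes $\{H_o\le t_p\}$ are pairwise disjoint, for some $t_p\to\infty$. Take $p$ large enough that $t_p>4$.

The group $\Delta_p$ acts freely on $\mathcal Z\setminus\bigcup F_o$. On the image of each punctured tube in the quotient, $H_o/2$ generates a free circle action, by Lemma 7.1. Perform the symplectic cut [Le] at $H_o=4$: delete $\{H_o<4\}$ and collapse the circles in the boundary.

The result is a closed symplectic 24-manifold $(X_p,\Omega)$. It contains disjoint connected symplectic divisors $E_1,\dots,E_n$, one for each $\Delta_p$-orbit of centres. Each is the reduced space of $H_o$ at level $4$.

*The Fano condition.* On $X_p\setminus\bigcup E_j$ we have $c_1=[\Omega]$, by §7.1. The Gysin sequence therefore gives
$$c_1(X_p)-[\Omega]=\sum_ja_j[E_j]$$
for some real numbers $a_j$. Evaluate on the line class $\ell$ in $E_j$.

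The normal bundle of $E_j$ has degree $-2$ on $\ell$, since we divided the Hopf circle bundle by $\pm1$. Also $c_1(E_j)\cdot\ell=6$. Hence
$$c_1(X_p)\cdot\ell=6-2=4=[\Omega]\cdot\ell .$$
So $-2a_j=0$ for each $j$, and $X_p$ is a symplectic Fano manifold.

*Simple connectivity.* The manifold $\mathcal Z$ is simply connected, and the sets $F_o$ have real codimension $12$. Hence $\pi_1(X_p\setminus\bigcup E_j)=\Delta_p$. A meridian of $E_j$ lifts to half an orbit of $H_o$, so it represents the reflection in $o$. Restoring the divisors therefore kills all the reflections. They generate $\Delta_p$, so $\pi_1(X_p)=1$.

*Unboundedness.* Put $B_p=(\Delta_p\cap\Gamma(p))\backslash(\mathbb H^6\times\mathbb H^6)$. Its injectivity radius tends to infinity, and hence so does its volume. By Gauss–Bonnet, $\chi(B_p)$ is a fixed positive multiple of this volume.

The complement of the divisors is doubly covered by a $(\mathbb{CP}^3)^2$-bundle over $B_p$ with neighbourhoods of $n$ fibres removed. Each divisor has Euler characteristic $6\cdot16$. Thus
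$$\chi(X_p)=\tfrac12\cdot16\,\big(\chi(B_p)-n\big)+96n=8\chi(B_p)+88n\longrightarrow\infty .$$

Since $t_p\to\infty$, the deleted tubes occupy a proportion of the volume that tends to zero. So $c_1^{12}[X_p]=\int_{X_p}\Omega^{12}\to\infty$ as well. By [KMM], smooth Fano varieties of complex dimension $12$ have bounded Euler characteristic. This completes the proof. ∎

## References

[ABM] M. Abreu, M. S. Borman, D. McDuff, *Displacing Lagrangian toric fibers by extended probes*, Algebr. Geom. Topol. 14 (2014).

[Ba] C. Bavard, *Longueur stable des commutateurs*, Enseign. Math. 37 (1991).

[Br] J. Brendel, *Hamiltonian classification of toric fibres and symmetric probes*, arXiv:2302.00334.

[Ca] D. Calegari, *scl*, MSJ Memoirs 20, 2009.

[Ch] Yu. Chekanov, *Lagrangian tori in a symplectic vector space and global symplectomorphisms*, Math. Z. 223 (1996).

[En] M. Entov, *Commutator length of symplectomorphisms*, Comment. Math. Helv. 79 (2004).

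[EP] M. Entov, L. Polterovich, *Rigid subsets of symplectic manifolds*, Compos. Math. 145 (2009).

[FKP] J. Fine, K. Krasnov, D. Panov, *A gauge theoretic approach to Einstein 4-manifolds*, New York J. Math. 20 (2014).

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[FP] J. Fine, D. Panov, *Hyperbolic geometry and non-Kähler manifolds with trivial canonical bundle*, Geom. Topol. 14 (2010), 1723–1763; section numbers refer to arXiv:0905.3237.

[Go] M. Gotay, *On coisotropic imbeddings of presymplectic manifolds*, Proc. Amer. Math. Soc. 84 (1982).

[KMM] J. Kollár, Y. Miyaoka, S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).

[KSZ] P. Konstantis, S. Sabatini, L. Zoller, *Finiteness and boundedness of positive monotone Hamiltonian GKM₃ spaces*, arXiv:2606.28768.

[Le] E. Lerman, *Symplectic cuts*, Math. Res. Lett. 2 (1995).

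[LP] N. Lindsay, D. Panov, *S¹-invariant symplectic hypersurfaces in dimension 6 and the Fano condition*, J. Topol. 12 (2019).

[Ma] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[Mc1] D. McDuff, *The structure of rational and ruled symplectic 4-manifolds*, J. Amer. Math. Soc. 3 (1990).

[Mc2] D. McDuff, *Displacing Lagrangian toric fibers via probes*, Proc. Sympos. Pure Math. 82 (2011).

[OO] H. Ohta, K. Ono, *Notes on symplectic 4-manifolds with b₂⁺ = 1, II*, Internat. J. Math. 7 (1996).

[Po] L. Polterovich, *Gromov's K-area and symplectic rigidity*, Geom. Funct. Anal. 6 (1996).

[Re] A. Reznikov, *Symplectic twistor spaces*, Ann. Global Anal. Geom. 11 (1993).

[Sm] S. Smale, *Diffeomorphisms of the 2-sphere*, Proc. Amer. Math. Soc. 10 (1959).

[Sy] M. Symington, *Four dimensions from two in symplectic topology*, Proc. Sympos. Pure Math. 71 (2003).

[WM] D. Witte Morris, *Introduction to Arithmetic Groups*, Deductive Press, 2015.
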